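# The spectral theorem for internal waves in a two-dimensional aquarium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Poincaré operator of a convex plane aquarium up to unitary equivalence, apart from finitely many exceptional frequencies. The aquarium may be a smooth oval, a polygon, or piecewise analytic. No hyperbolicity or Diophantine condition is assumed. Frequencies with irrational rotation number carry no spectral measure. The mode-locked frequencies carry Lebesgue spectrum of infinite multiplicity, and the singular subspace is generated exactly by the neutral closed rays. In particular, piecewise analytic convex domains have no singular continuous spectrum, and a generic smooth oval has purely absolutely continuous spectrum. We also show that the energy of free waves concentrates on closed rays, and that periodic forcing can sustain linear energy growth exactly when a closed ray exists.

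## 1. Introduction

Internal waves in a bounded domain $\Omega\subset\mathbb R^2_{x,y}$ are governed by

$$(\partial_t^2\Delta+\partial_y^2)u=f\cos\lambda t,\qquad u|_{\partial\Omega}=0,\qquad u|_{t=0}=\partial_tu|_{t=0}=0. \tag{1}$$

Let $H=H^1_0(\Omega)$, with norm $\|u\|=\|\nabla u\|_{L^2}$. Define $A=\Delta^{-1}\partial_y^2$ by $\langle Au,v\rangle=\int u_y\bar v_y$. This is unitarily equivalent to the Poincaré operator $P=\partial_y^2\Delta^{-1}$ of Dyatlov, Wang and Zworski [DWZ]. Put $\Lambda=A^{1/2}$, and let $E$ be the spectral measure of $\Lambda$. Neither $0$ nor $1$ is an eigenvalue, so $E$ is carried by $(0,1)$.

The problem of finding the spectral type of $\Lambda$ goes back to Sobolev and Aleksandryan. In the words of [DWZ], the structure of the spectrum "is far from clear".

### Previous results

- John [Jo] related the stationary problem to a circle map, now called the chess billiard.
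- The spectrum is $[0,1]$, and continuous spectrum can occur (Aleksandryan [Al], Ralston [Ra]). Ellipses and untilted rectangles have pure point spectrum (see [CL]).
- Fokin [Fo] constructed domains with singular spectrum. Troitskaya [Tr] constructed waves belonging to the absolutely continuous spectrum in certain domains with corners. Her papers also describe the older literature.
- For smooth domains, [DWZ] proves a limiting absorption principle and absolute continuity on intervals where the billiard is Morse–Smale. Li [L2] extends this to certain domains with straight corners, provided that no corner is periodic.
- For smooth domains, a frequency with irrational rotation number is not an eigenvalue. If the rotation number is Diophantine, the spectral measures of smooth data vanish there to infinite order (Li [L1], Colin de Verdière–Li [CL]).

These results concern particular domains, particular solutions, or particular frequencies. To our knowledge, the contribution of the remaining frequencies was unknown even for analytic ovals. Those frequencies include the uncountably many with Liouville rotation number.

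### Setting

Throughout, $\Omega$ is a bounded Lipschitz domain. Its boundary $\Gamma$ is a Jordan curve made of finitely many regular arcs, each $C^3$ up to its endpoints. We call the endpoints *corners*; a closed $C^3$ curve has none. We parametrize $\Gamma$ counterclockwise by arc length. For $\lambda\in(0,1)$ put

$$c=c(\lambda)=\frac{\sqrt{1-\lambda^2}}{\lambda},\qquad \ell_\pm=y\pm cx,\qquad \partial_\pm=\partial_x\mp c\,\partial_y .$$

Thus $\partial_\pm\ell_\pm=0$. We call $\lambda$ **simple** if the following hold for each sign.

- The function $\ell_\pm|_\Gamma$ has exactly two local extrema, called its *extreme points*.
- Its one-sided derivatives vanish only at extreme points that are not corners, and there its second derivative is nonzero.

For smooth $\Gamma$ this is the $\lambda$-simplicity of [DWZ]. The set $\mathcal S$ of simple frequencies is open.

For $\lambda\in\mathcal S$, the level sets of $\ell_\pm$ in $\Omega$ are segments, the *$\pm$ chords*. Let $\gamma_\pm$ be the involution of $\Gamma$ that exchanges their endpoints. The chess billiard is $b=b_\lambda=\gamma_+\gamma_-$. Let $\rho(\lambda)$ be its rotation number and $\operatorname{Per}(\lambda)$ its set of periodic points. Put

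$$\mathcal T=\{\lambda\in\mathcal S:\rho(\lambda)\text{ is rational}\}.$$

The components of $\mathcal T$ are countably many points and intervals, which we call **tongues**.

A **closed ray** is a finite orbit of the group generated by $\gamma_\pm$, together with the chords joining its points. It may reduce to a single corner. It is **regular** if it contains no corner and no extreme point.

By Lemma 1 below, the regular closed rays of all simple frequencies form a one-dimensional manifold $\mathcal O$. The position of a vertex is a local coordinate, and the frequency is a $C^2$ function $\psi:\mathcal O\to\mathcal T$. A regular closed ray is **neutral** if $d\psi=0$ there. Equivalently, its return map has derivative $1$. We give $\mathcal O$ the Lebesgue measure class.

### Results

**Theorem A.**

1. $E(\mathcal S\setminus\mathcal T)=0$.
2. The restriction of $\Lambda$ to $E(\mathcal S)H$ is unitarily equivalent to

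$$\big(\text{multiplication by }\psi\text{ on }L^2(\mathcal O)\big)\ \oplus\ \big(\text{multiplication by }\lambda\text{ on }L^2(\mathcal T,d\lambda;\ell^2)\big).$$

So, over $\mathcal S$, the absolutely continuous part is Lebesgue measure on $\mathcal T$ with infinite multiplicity. By Sard's theorem, the singular part is multiplication by $\psi$ on $L^2$ of the set of neutral rays. In particular, $\lambda\in\mathcal S$ is an eigenvalue exactly when $\operatorname{Per}(\lambda)$ has positive length.

**Corollary B.** Let $\Omega$ be convex. Suppose that each boundary arc is straight or has only finitely many points of zero curvature. Then all but finitely many frequencies are simple, and the following hold.

1. $\Lambda$ has pure point spectrum if and only if no tongue has positive length.
2. If the arcs are analytic up to their endpoints, then $\Lambda$ has no singular continuous spectrum. Every free wave $e^{it\Lambda}u$, $u\in H$, is then an almost periodic function plus a term tending to $0$ in $L^2(\Omega)$.
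3. For a residual set of $C^\infty$ domains with positive curvature, the spectrum is purely absolutely continuous, with infinite multiplicity.

Part 2 includes every convex polygon, in particular the trapezoids used in experiments.

**Theorem C (free waves).** Let $K$ be a compact subset of a tongue and let $u\in E(K)H$. Let $Y\subset\overline\Omega$ be a compact set that meets no closed ray with frequency in $K$. Then

$$\int_Y|\nabla e^{it\Lambda}u|^2\to0\qquad(t\to\pm\infty).$$

By Theorem A(1), such vectors $u$ span a dense subspace of $E(\mathcal S)H$, even if the sets $K$ are required to be arbitrarily small.

For real $f\in L^2(\Omega)$ and the solution $u$ of (1), put $\mathcal E^*(t)=\sup_{0\le s\le t}\big(\|\partial_su\|^2+\|\Lambda u\|^2\big)$.

**Theorem D (forced waves).** Let $\lambda\in\mathcal S$.

1. If $\rho(\lambda)$ is irrational, there are times $t_n\to\infty$ such that $\mathcal E^*(t_n)=o(t_n)$ for every $f$.
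2. If $\rho(\lambda)$ is rational, then $\liminf_{t\to\infty}\mathcal E^*(t)/t>0$ for all $f$ outside a proper closed subspace.
3. If $\lambda$ has a neutral regular closed ray, then $\liminf_{t\to\infty}\mathcal E^*(t)/t^{3/2}>0$ for all $f$ outside a proper closed subspace.

We make no claim at non-simple frequencies, and we do not recover the wave front set information of [DWZ]. We also do not decide whether ellipses are the only smooth ovals with pure point spectrum. Corollary B(1) reduces that question to dynamics.

### Method

We write a wave as the difference of two $H^1$ functions that are nearly constant along the two families of chords. We then prove length–area inequalities along towers of the circle map. At every irrational rotation number, these inequalities identify a sequence of spectral scales on which the spectral density tends to zero.

Several ingredients are classical. We use Denjoy's distortion estimate and the Katok–Herman ergodicity argument (see [He]). Section 5 is in the spirit of Kato's smooth operators [Ka]. Superposing step functions along closed rays goes back to [Al] and [Ra]; the new point is that these waves exhaust the singular subspace. Theorem A(1) is a spectral counterpart of the results on invariant distributions in [AK] and [NT], which we do not use.

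We write $a\lesssim a'$ for $a\le \mathrm{const}\cdot a'$, and $a\asymp a'$ when $a\lesssim a'\lesssim a$.

## 2. Dynamics

### 2.1. A fixed frequency

Fix $\lambda\in\mathcal S$. Let $\Phi$ be the set of points that are extreme for both $\ell_+$ and $\ell_-$. These points are corners. They are exactly the fixed points of $b$, because $\gamma_+p=\gamma_-p$ forces both to equal $p$. Let $d(p)$ be the distance along $\Gamma$ from $p$ to $\Phi$, with $d\equiv1$ if $\Phi=\emptyset$. Put

$$L_\pm(p)=|\gamma_\pm p-p|\ \text{ (Euclidean length)},\qquad k_\pm(p)=|d\ell_\pm/dp|.$$

Near an extreme point that is not a corner, $\ell_\pm$ is a constant plus or minus $\theta^2$, for a $C^2$ coordinate $\theta$. There $\gamma_\pm$ is $\theta\mapsto-\theta$. Elsewhere, the inverse function theorem applies on each side. Hence:

**(G1)** The maps $\gamma_\pm$ are bi-Lipschitz and piecewise $C^2$. In particular, $\log|\gamma_\pm'|$ has bounded variation, and $d\circ\gamma_\pm\asymp d$.

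The length $L_\pm$ is comparable to the distance to the extreme points of $\ell_\pm$. The function $k_\pm$ is comparable to $L_\pm$ near those extreme points that are not corners, and to $1$ elsewhere. Choose a Lipschitz partition of unity $\chi_++\chi_-=1$ on $\Gamma$, with $\chi_\pm=0$ near the extreme points of $\ell_\pm$ that are not in $\Phi$. Then:

**(G2)** $L_\pm\lesssim k_\pm d$ on $\Gamma$. On $\operatorname{supp}\chi_\pm$ we have $k_\pm\asymp1$ and $L_\pm\asymp d$.

**(G3)** The map $X_\pm(p,\tau)=p+\tau(\gamma_\pm p-p)$, $0<\tau<1$, covers $\Omega$ twice, with Jacobian $L_\pm k_\pm/\sqrt{1+c^2}$.

The constants here and in §§2.2 and 3 are locally uniform in $\lambda\in\mathcal S$. Indeed, the nondegeneracy conditions are locally uniform, and $\chi_\pm$ can be kept locally fixed.

### 2.2. Wandering arcs

Suppose $\rho(\lambda)$ is rational with denominator $q$. Then $\operatorname{Per}(\lambda)$ is the fixed point set of $b^q$. The map $b$ permutes the complementary arcs in cycles of length $q$, and on each of them $b^q$ is conjugate to a translation of $\mathbb R$. So the infinite dihedral group generated by $\gamma_\pm$ acts properly discontinuously on $\Gamma\setminus\operatorname{Per}(\lambda)$.

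Call a closed arc $J$ **wandering** if $b^qJ\cap J=\emptyset$. Every nonperiodic point is interior to such an arc. The iterates $J_j=b^jJ$, $j\in\mathbb Z$, of a wandering arc are pairwise disjoint. With $r_j=\min_{J_j}d\,/\,|J_j|$, we have

$$\max_{J_j}d\lesssim\min_{J_j}d,\qquad r_j\gtrsim1,\qquad r_{j+1}\asymp r_j. \tag{2}$$

This is clear if $\Phi=\emptyset$. Otherwise $q=1$. For any $z\in J_j$, the arc $J_j$ then lies between $b^{-1}z$ and $bz$. Since $b$ is bi-Lipschitz and fixes $\Phi$, we get $|J_j|\lesssim d(z)$, and (2) follows.

### 2.3. Varying the frequency

On a component of $\mathcal S$, lift $\gamma_\pm^\lambda$ to decreasing involutions of $\mathbb R$, continuously in $\lambda$. As $\lambda$ increases, the $+$ chords turn counterclockwise and the $-$ chords turn clockwise. This gives the following monotonicity (compare [DWZ, §2.2]).

**(M)** For fixed $p$, the function $\pm\gamma_\pm^\lambda(p)$ is strictly increasing in $\lambda$, except that it is constant when $p$ is a corner extreme for $\ell_\pm$. The extreme points of $\ell_+$ are nondecreasing in $\lambda$, and those of $\ell_-$ are nonincreasing.

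The set $\Phi$ is constant on the component. If it is nonempty, the component is a single tongue and $\operatorname{Per}(\lambda)=\Phi$. If it is empty, $b_\lambda(p)$ is strictly increasing in $\lambda$. In both cases the lifted rotation number is continuous and nondecreasing, so there are countably many tongues.

**Lemma 1.**

(a) Within a tongue with $\Phi=\emptyset$, the sets $\operatorname{Per}(\lambda)$ are pairwise disjoint. Distinct closed chords $[p,\gamma_+^\lambda p]$, with $\lambda$ in the tongue and $p\in\operatorname{Per}(\lambda)$, are disjoint. The same holds for the $-$ chords.

(b) Only countably many closed rays, other than points of $\Phi$, fail to be regular.

(c) A regular closed ray is a cycle of distinct points $p_0,\dots,p_{2q-1}$, with $p_{2q}=p_0$. Here $p_{j+1}=\gamma_+p_j$ for even $j$, and $p_{j+1}=\gamma_-p_j$ for odd $j$. The nearby closed rays with $2q$ vertices form a $C^2$ family $p_j(\xi)$, $\lambda=\psi(\xi)$, where $\xi=p_0$ ranges over an arc $J$. This family is analytic if the boundary arcs are. If $J$ is small, the arcs $p_j(J)$ are disjoint, and each map

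$$(\xi,\tau)\mapsto(1-\tau)p_j(\xi)+\tau p_{j+1}(\xi)$$

is a diffeomorphism of $J\times[0,1]$ onto a strip $\Sigma_j\subset\overline\Omega$.

*Proof.* (a) Take $\lambda<\lambda'$ in the tongue, and lifts $p,p'$ of points of $\operatorname{Per}(\lambda)$ and $\operatorname{Per}(\lambda')$. The maps $b_\lambda^q$ and $b_{\lambda'}^q$ translate these points by the same amount. Strict monotonicity therefore gives $p\ne p'$.

If $p'<p$, then $\gamma_+^{\lambda'}p'>\gamma_+^\lambda p$ by (M). Suppose instead that $p'>p$ and $\gamma_+^{\lambda'}p'\ge\gamma_+^\lambda p$. Applying $\gamma_-$ and $\gamma_+$ alternately gives $b_{\lambda'}^{-q}p'\le b_\lambda^{-q}p$. This says $p'\le p$, a contradiction.

Thus the involution equal to $\gamma_+^\lambda$ on $\operatorname{Per}(\lambda)$ and to $\gamma_+^{\lambda'}$ on $\operatorname{Per}(\lambda')$ reverses cyclic order. The endpoints of two of its chords cannot interlace, so the chords do not meet. The $-$ chords are treated in the same way.

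(b) Such a ray is either a chain between two extreme points or a cycle through a corner. Start at an end of the chain, or at the corner, and follow the same number of chords at nearby frequencies.

By (M) and induction, each point reached through a $\pm$ chord moves strictly in the direction $\pm$ as $\lambda$ increases. If the last chord has sign $\pm$, the point it must reach is either the fixed corner or an extreme point of $\ell_\mp$. That point moves weakly in the opposite direction. So, for a given starting point and number of chords, the possible frequencies are isolated.

(c) A finite orbit on which neither involution has a fixed point is an alternating cycle. Its chords meet $\Gamma$ transversally, away from corners. Variations of the chain therefore satisfy

$$\dot p_{j+1}=-\alpha_j\dot p_j+(-1)^j\beta_j\dot\lambda,\qquad \alpha_j,\beta_j>0.$$

With $e_j=(-1)^j\dot p_j$, this reads $e_{j+1}=\alpha_je_j-\beta_j\dot\lambda$. Taking $e_0=0$ and $\dot\lambda=1$ gives $e_{2q}<0$. So the implicit function theorem solves $p_{2q}=p_0$ for $\lambda=\psi(\xi)$.

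Along this family $e_0=e_{2q}=1$. In particular, $\psi'=0$ exactly when $\prod\alpha_j=1$. All the $e_j$ are positive, by forward induction if $\psi'\le0$ and by backward induction if $\psi'>0$. Hence both endpoints of each chord move strictly to the same side of it. The Jacobian of the displayed map is therefore nonzero for $0\le\tau\le1$, which proves (c). ∎

We call a small closed arc $J$ as in (c) a **chart**. The manifold $\mathcal O$ is a countable union of charts with disjoint interiors. The frequencies of each chart lie in a single tongue.

## 3. From waves to functions on the circle

Call a pair $F=(F_+,F_-)\in H^1(\Omega)^2$ **matched** if its two components have the same trace on $\Gamma$. For a fixed $\lambda$, put

$$N(F)^2=\sum_\pm\|\nabla F_\pm\|_{L^2}^2,\qquad D(F)^2=\sum_\pm\|\partial_\pm F_\pm\|_{L^2}^2 .$$

**Lemma 2.** Let $I\subset(0,1)$ be a compact interval containing $\lambda$, and let $C=c(\Lambda)$ on $E(I)H$. There is a bounded linear map $u\mapsto F[u]$ from $E(I)H$ to matched pairs such that

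$$u=F_+[u]-F_-[u],\qquad \partial_xF_\pm[u]=\pm\partial_yF_\pm[Cu]. \tag{3}$$

Consequently,

$$N(F[u])\asymp\|u\|,\qquad D(F[u])\lesssim\|(\Lambda-\lambda)u\|. \tag{4}$$

Conversely, if $F$ is any matched pair, then $u=F_+-F_-\in H$ and $\|(\Lambda-\lambda)u\|\lesssim D(F)$.

*Proof.* We have $(Au)_{xx}=((1-A)u)_{yy}$, and $\Omega$ is simply connected and Lipschitz. So there is a unique $Su\in H^1(\Omega)$ of mean zero with

$$(Su)_x=((1-A)u)_y,\qquad (Su)_y=(Au)_x .$$

Put $\pi[u]=S(A(1-A))^{-1/2}u$. Since $C=(1-A)^{1/2}A^{-1/2}$,

$$\pi[u]_x=(Cu)_y,\qquad \pi[u]_y=(C^{-1}u)_x. \tag{5}$$

Then $F_\pm[u]=\frac12(\pi[u]\pm u)$ satisfies (3). It follows that $\partial_\pm F_\pm[u]=\pm\partial_yF_\pm[(C-c)u]$, which gives (4).

For the converse, let $v\in C_c^\infty(\Omega)$. Then

$$\langle(A-\lambda^2)u,v\rangle=-\lambda^2\int(u_x\bar v_x-c^2u_y\bar v_y)=-\lambda^2\int\big(\partial_+F_+\,\partial_-\bar v-\partial_-F_-\,\partial_+\bar v\big).$$

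Finally, $\|(\Lambda-\lambda)u\|\le\lambda^{-1}\|(A-\lambda^2)u\|$. ∎

The definition of $F[u]$ does not depend on $I$. From now on $\lambda$ is simple.

**Lemma 3.** For every matched pair $F$ there is a function $w$, locally absolutely continuous on $\Gamma\setminus\Phi$, such that

$$\int_\Gamma d\,|w'|^2\lesssim N(F)^2,\qquad \int_\Gamma\frac{|w\circ b-w|^2}{d}\lesssim D(F)^2, \tag{6}$$

$$\int_\Gamma\int_0^1|F_\pm(X_\pm(p,\tau))-w(p)|^2\,d\tau\,dp\lesssim D(F)^2. \tag{7}$$

*Proof.* Let $w_*$ be the common trace, and put $m_\pm(p)=\int_0^1F_\pm(X_\pm(p,\tau))\,d\tau$. The next two estimates each involve a single $H^1$ function, so by density it suffices to check them for smooth functions.

Integrate along chords, and use $L_\pm^2/d\lesssim L_\pm k_\pm$ together with (G3). This gives

$$\int_\Gamma\sup_{0\le\tau\le1}\frac{|F_\pm\circ X_\pm-w_*|^2}{d}\lesssim\int_\Gamma\int_0^1L_\pm k_\pm\,|\partial_\pm F_\pm|^2\circ X_\pm\lesssim D(F)^2. \tag{8}$$

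Next, $|\partial_pX_\pm|\lesssim1$, and $d\asymp L_\pm k_\pm$ on $\operatorname{supp}\chi_\pm$. Therefore

$$\int_{\operatorname{supp}\chi_\pm}d\,|m_\pm'|^2\lesssim N(F)^2 .$$

Set $w=\chi_+m_++\chi_-m_-$. By (8), the functions $m_\pm-w_*$, $\;w-w_*$ and $w_*\circ\gamma_\pm-w_*$ have norm $\lesssim D(F)$ in $L^2(\Gamma)$ with weight $1/d$. With (G1), this proves (7) and the second part of (6). The first part follows from

$$w'=\chi_+m_+'+\chi_-m_-'+\chi_+'(m_+-m_-)$$

and $D(F)\lesssim N(F)$. ∎

A **tower** is a sequence of closed arcs $J_j=b^jJ$, $0\le j<n\le\infty$, of one of two kinds:

- $J$ is wandering; or
- $\Phi=\emptyset$ and no point lies in more than four of the arcs.

Put $r_j=\min_{J_j}d/|J_j|$ as before. Identify $J$ affinely with $[0,1]$, and regard $w_j=w\circ b^j|_J$ as a function on $[0,1]$.

**Lemma 4.** For every tower,

$$\sum_jr_j\|w_j'\|_{L^2(0,1)}^2\lesssim N(F)^2,\qquad \sum_jr_j^{-1}\|w_{j+1}-w_j\|_{L^2(0,1)}^2\lesssim D(F)^2. \tag{9}$$

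The constants do not depend on the tower.

*Proof.* The oscillation of $\log(b^j)'$ on $J$ is at most the sum of the variations of $\log b'$ on $J_0,\dots,J_{j-1}$. This sum is at most $4\operatorname{Var}(\log b')$. So we have Denjoy's estimate

$$(b^j)'\asymp|J_j|/|J|\quad\text{a.e. on }J. \tag{10}$$

By (10), and by (2) when $\Phi\neq\emptyset$, the $j$th terms in (9) are bounded by constant multiples of $\int_{J_j}d\,|w'|^2$ and $\int_{J_j}|w\circ b-w|^2/d$. Sum over $j$ and use (6). ∎

We measure spectral mass as follows. For $f\in L^2(\Omega)$ put $g_f=-\Delta^{-1}f$, so that $\langle u,g_f\rangle=\int u\bar f$. The vectors $g_f$ are dense in $H$. Let $\mu_f$ be the spectral measure of $g_f$, and put

$$Q_\varepsilon(u)=\varepsilon\|u\|^2+\varepsilon^{-1}\|(\Lambda-\lambda)u\|^2 .$$

The spectral theorem and the Cauchy–Schwarz inequality give

$$\Pi_f(\lambda,\varepsilon):=\int\frac{\varepsilon\,d\mu_f(\omega)}{(\omega-\lambda)^2+\varepsilon^2}=\sup_{Q_\varepsilon(u)\le1}\Big|\int_\Omega u\bar f\Big|^2. \tag{11}$$

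## 4. Irrational rotation numbers

**Proposition 5.** If $\rho(\lambda)$ is irrational, there are $\varepsilon_n\to0$ such that $\Pi_f(\lambda,\varepsilon_n)\to0$ for every $f\in L^2(\Omega)$.

*Proof.* Here $\Phi=\emptyset$ and $d\equiv1$. Denjoy's theorem holds for piecewise $C^2$ circle homeomorphisms whose derivative is bounded away from zero [He, Ch. VI]. So $b$ is topologically conjugate to the rotation by $\rho$.

*Step 1: the scales.* Let $q_n\ge3$ be the denominators of the convergents of $\rho$. The points $j\rho$, $0\le j<q_n$, lie one in each of $q_n$ equal half-open arcs partitioning $\mathbb R/\mathbb Z$. Let $J$ correspond under the conjugacy to any closed arc of length $2/q_n$. Then $J_0,\dots,J_{q_n-1}$ cover $\Gamma$ and form a tower. Fix one such tower for each $n$, and define

$$\varepsilon_n^{-1}=\sum_{j<q_n}r_j=\sum_{j<q_n}|J_j|^{-1}\ge q_n/|\Gamma| .$$

*Step 2: a Poincaré inequality.* By the first part of (9), some index $i$ has $\|w_i'\|^2_{L^2}\lesssim\varepsilon_nN(F)^2$. By the second part and Cauchy–Schwarz, $\|w_j-w_i\|_{L^2}^2\lesssim\varepsilon_n^{-1}D(F)^2$ for every $j$.

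Let $a$ be the mean of $w_i$. We obtain a bound for $\|w_j-a\|_{L^2}^2$ that is independent of $j$. Multiply it by $|J_j|$, use (10), and sum over $j$:

$$\int_\Gamma|w-a|^2\lesssim\varepsilon_nN(F)^2+\varepsilon_n^{-1}D(F)^2. \tag{12}$$

*Step 3: ergodicity.* Let $B\subset\Gamma$ be a $b$-invariant set of positive length. Take towers as in Step 1 whose bases $J$ contain a density point of $B$ and shrink to it. By (10),

$$|\Gamma\setminus B|\le\sum_j|J_j\setminus B|\lesssim|J\setminus B|/|J|\to0 .$$

So every $b$-invariant function in $L^2(\Gamma)$ is constant.

*Step 4: conclusion.* By (11), it suffices to show that $Q_{\varepsilon_n}(u_n)\le1$ implies $u_n\to0$ weakly in $L^2(\Omega)$. Fix a compact interval $I\subset(0,1)$ with $\lambda$ in its interior. Since $\|(1-E(I))u_n\|\lesssim\sqrt{\varepsilon_n}$, we may assume $u_n\in E(I)H$.

Apply Lemma 3 to $F[u_n]$. Let $v_n=w-a_n$, where $a_n$ is the constant in (12). By (4), (6) and (12), the sequence $v_n$ is bounded in $L^2(\Gamma)$, and $v_n\circ b-v_n\to0$. By Step 3, every subsequence has a further subsequence that converges weakly to a constant $\kappa$.

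Along this subsequence, (7) and (G3) show that both $F_+[u_n]-a_n$ and $F_-[u_n]-a_n$ converge weakly to $\kappa$ in $L^2(\Omega)$. Their difference $u_n$ therefore converges weakly to $0$. ∎

**Proof of Theorem A(1).** We have $\mu_f([\lambda-\varepsilon,\lambda+\varepsilon])\le2\varepsilon\,\Pi_f(\lambda,\varepsilon)$. So $\mu_f$ has lower derivative zero, with respect to Lebesgue measure, at every point of $\mathcal S\setminus\mathcal T$. A finite Borel measure gives no mass to the set where its lower derivative vanishes [Ma, Lemma 2.13]. Hence $E(\mathcal S\setminus\mathcal T)g_f=0$ for all $f$. ∎

## 5. Away from the closed rays

For a compact subset $K$ of a tongue, define the compact sets

$$Z_\pm(K)=\bigcup_{\lambda\in K}\ \bigcup_{p\in\operatorname{Per}(\lambda)}[p,\gamma_\pm^\lambda p]\ \subset\ \overline\Omega .$$

**Proposition 6.** Let $u\in E(K)H$, and let $Y\subset\overline\Omega\setminus Z_\pm(K)$ be compact.

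(a) $\nabla F_\pm[e^{it\Lambda}u]\to0$ in $L^2(Y)$ as $|t|\to\infty$.

(b) If $K$ has Lebesgue measure zero, then $\nabla F_\pm[u]=0$ a.e. on $Y$.

*Proof.* We treat the sign $+$.

*Step 1: an $H^{1/2}$ estimate.* Let $J$ be wandering, and let $a$ be the mean of $w$ on $J$. We claim that

$$\|w-a\|_{H^{1/2}(J)}^2\lesssim N(F)\,D(F). \tag{13}$$

Use the infinite tower over $J$. Let $a_j(\nu)$, $\nu\ge1$, be the cosine coefficients of $w_j$ on $[0,1]$. By (9) and $r_j\gtrsim1$, we have $a_j(\nu)\to0$ as $j\to\infty$. Therefore

$$\sum_\nu\nu|a_0(\nu)|^2\le\sum_{\nu,j}|a_j(\nu)-a_{j+1}(\nu)|\cdot\nu\big(|a_j(\nu)|+|a_{j+1}(\nu)|\big).$$

Apply Cauchy–Schwarz with weights $r_j^{-1}$ and $r_j$. By (9) and $r_{j+1}\asymp r_j$, the right side is $\lesssim D(F)N(F)$. The left side is comparable to the squared norm in (13).

*Step 2: approximation by a plane wave.* Fix $X_0\in Y$ and $\lambda_0\in K$. We claim that there are neighborhoods $O$ of $X_0$ and $V$ of $\lambda_0$ with the following property. For every $\lambda\in K\cap V$ and every matched pair $F$, there are $m\in H^{1/2}(\mathbb R)$ and a constant $a$ such that, uniformly in $\lambda$,

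$$\|m\|_{H^{1/2}}^2\lesssim N(F)D(F),\qquad \|F_+-a-m\circ\ell_+^\lambda\|_{L^2(O\cap\Omega)}\lesssim D(F). \tag{14}$$

Let $p_0$ be an endpoint of the closed $+$ chord through $X_0$ at frequency $\lambda_0$. This chord may be a single extreme point. The point $p_0$ is not periodic. So a small arc $J$ about it is wandering for all $\lambda\in K$ near $\lambda_0$.

If $p_0$ is not extreme for $\ell_+^{\lambda_0}$, take $J$ free of such points and put $J^\lambda=J$. Otherwise let $J^\lambda$ be the part of $J$ on one side of the nearby extreme point of $\ell_+^\lambda$. For small $O$ and $V$, every $+$ chord that meets $O\cap\Omega$ has an endpoint in $J^\lambda$.

Define $m$ on the interval $\ell_+^\lambda(J^\lambda)$ by $m\circ\ell_+^\lambda=w-a$. Up to uniformly bi-Lipschitz changes of variable, $\ell_+^\lambda|_{J^\lambda}$ is either the identity or $p\mapsto p^2$ on $[0,1]$. The second map does not increase the $H^{1/2}$ seminorm, because with $s=p^2$,

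$$\frac{ds\,ds'}{(s-s')^2}=\frac{4pp'}{(p+p')^2}\,\frac{dp\,dp'}{(p-p')^2}\le\frac{dp\,dp'}{(p-p')^2}.$$

Extend $m$ to $\mathbb R$ by reflection and a cutoff. Then (14) follows from (13) and (7).

*Step 3: a representation formula.* For fixed $X_0$, finitely many of the neighborhoods $V$ cover $K$. Split $u$ accordingly into finitely many spectral pieces. Since $Y$ is compact, it suffices to prove (a) and (b) on $O\cap\Omega$, assuming $K\subset V$.

Take a grid of half-open intervals of length $\varepsilon$, and let $I_i$ be those that meet $K$. Choose $\lambda_i\in I_i\cap K$ and put $u_i=E(I_i)u$. Apply (14) at $\lambda_i$ to $F[u_i]$, obtaining $m_i$. By (4), $\|m_i\|^2_{H^{1/2}}\lesssim\varepsilon\|u_i\|^2$. The $L^2$ errors in (14) add up to

$$O\Big(\sum_i\varepsilon\|u_i\|\Big)=O(\sqrt\varepsilon\,\|u\|).$$

Let $m^\varepsilon(\lambda)=\varepsilon^{-1}m_i$ for $\lambda\in I_i$, and let it be zero elsewhere. This family is bounded in $L^2(d\lambda;H^{1/2}(\mathbb R))$. Let $m$ be a weak limit along a sequence $\varepsilon\to0$. It is supported in $\lambda\in K$.

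For continuous $\varphi$ we have $\sum_i\varphi(\lambda_i)u_i\to\varphi(\Lambda)u$. Also, the pushforward of a test function under $\ell_+^\lambda$ depends continuously on $\lambda$ in $L^2(\mathbb R)$. So we may pass to the limit in distributions on $O\cap\Omega$, and we get

$$\nabla F_+[\varphi(\Lambda)u]=\mathcal R(\varphi m),\qquad\text{where}\quad \mathcal Rm:=\nabla\int m\big(\lambda,y+c(\lambda)x\big)\,d\lambda. \tag{15}$$

*Step 4: conclusion.* If $K$ is null, then $m=0$, and (b) follows.

For (a), let $I\subset(0,1)$ be a compact interval containing $K$. Write $m$ by Fourier inversion in its second variable, with dual variable $\sigma$. The change of variables $(\lambda,\sigma)\mapsto\sigma(c(\lambda),1)$ has Jacobian $|\sigma c'(\lambda)|$. So Plancherel's theorem gives

$$\|\mathcal Rm\|_{L^2(\mathbb R^2)}^2\lesssim\int_I\int_{\mathbb R}|\sigma|\,|\hat m(\lambda,\sigma)|^2\,d\sigma\,d\lambda .$$

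Thus $\mathcal R$ is bounded from $L^2(I;H^{1/2})$ to $L^2(\mathbb R^2)$. If $m$ is smooth and compactly supported, integration by parts in $\lambda$ shows that $\mathcal R(e^{it\lambda}m)\to0$ uniformly on bounded sets. By density, $\mathcal R(e^{it\lambda}m)\to0$ in $L^2(\Omega)$ for every $m$. With (15), this proves (a). ∎

**Proof of Theorem C.** Apply Proposition 6(a) with both signs, and use (3). ∎

## 6. The absolutely continuous part

**Proposition 7.** Let $\lambda\in\mathcal T$ with $\operatorname{Per}(\lambda)\ne\Gamma$. There is an infinite-dimensional space $\mathcal W_\lambda\subset L^2(\Omega)$, spanned by real functions, such that each $v\in\mathcal W_\lambda$ satisfies

$$\Big|\int v\bar f\Big|^2\le C_v\liminf_{\varepsilon\to0}\Pi_f(\lambda,\varepsilon)\qquad\text{for all }f\in L^2(\Omega). \tag{16}$$

*Proof.* Define maps $g_j$, $j\in\mathbb Z$, by $g_0=\mathrm{id}$, $\;g_{j+1}=\gamma_+g_j$ for even $j$, and $g_{j+1}=\gamma_-g_j$ for odd $j$. The dihedral group acts properly discontinuously off $\operatorname{Per}(\lambda)$. Only countably many points there have a nontrivial stabilizer. So there is a wandering arc $J$ for which the arcs $J_j:=g_jJ$ are pairwise disjoint.

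None of these arcs contains an extreme point. By (G1), the estimates (2) and (10) hold for them, with $|g_j'|$ in place of $(b^j)'$.

*The limiting wave.* Let $h\in C_c^\infty(\operatorname{int}J)$. Define $h_j$ on $\Omega$ to equal $h(p)$ on the chord from $g_jp$ to $g_{j+1}p$, for $p\in J$, and to vanish elsewhere. The supports of the $h_j$ with even $j$ are disjoint, and so are those with odd $j$. Therefore

$$v_h=\sum_j(-1)^jh_j$$

is bounded. If $v_h=0$, then $\sum_{j\text{ even}}h_j$ is annihilated by both $\partial_+$ and $\partial_-$. It is then constant, which forces $h=0$. So $\mathcal W_\lambda=\{v_h\}$ is infinite-dimensional.

By (11), it suffices to construct $u_\varepsilon\in H$ with $Q_\varepsilon(u_\varepsilon)\lesssim1$ and $u_\varepsilon\to v_h$ in $L^2(\Omega)$. Constants may now depend on $J$ and $h$.

*Truncation.* By (G2), (G3) and (10),

$$\|\nabla h_j\|_{L^2}^2\lesssim\int_{J_j}\frac{L_\pm}{k_\pm}\,|(h\circ g_j^{-1})'|^2\lesssim r_j .$$

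Put $R_0=0$. Put $R_j=r_1+\dots+r_j$ for $j>0$, and $R_j=r_{j+1}+\dots+r_0$ for $j<0$. For $0<\varepsilon\le1$, let $a_j=\max(0,1-\varepsilon R_j)$. Then $|a_j-a_{j-1}|\le\min(1,\varepsilon r_j)$. By (2), the indices with $a_j\ne0$ or $a_{j-1}\ne0$ are finite in number and satisfy $\sum r_j\lesssim1/\varepsilon$. Set

$$G_+=\sum_{j\text{ even}}a_jh_j,\qquad G_-=\sum_{j\text{ odd}}a_jh_j .$$

Then $\partial_\pm G_\pm=0$ and $\|\nabla G_\pm\|^2_{L^2}\lesssim1/\varepsilon$. Also, $G_+-G_-\to v_h$ in $L^2$.

The boundary mismatch $e=(G_+-G_-)|_\Gamma$ equals $\pm(a_j-a_{j-1})\,h\circ g_j^{-1}$ on $J_j$, and it vanishes elsewhere. Summing over the indices above,

$$\int_\Gamma\frac{|e|^2}{d}\lesssim\sum\frac{(\varepsilon r_j)^2}{r_j}\lesssim\varepsilon,\qquad \int_\Gamma d\,|e'|^2\lesssim\sum r_j\lesssim\frac1\varepsilon. \tag{17}$$

*Correcting the mismatch.* Define $B_\pm$ by linear interpolation along chords:

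$$B_\pm(X_\pm(p,\tau))=(1-\tau)(\chi_\pm e)(p)+\tau(\chi_\pm e)(\gamma_\pm p).$$

On the chords that carry $B_\pm$ we have $k_\pm\asymp1$ and $L_\pm\asymp d$. So, in the coordinates $(p,\tau)$,

$$|\partial_\pm B_\pm|\lesssim d^{-1}|\partial_\tau B_\pm|,\qquad |\nabla B_\pm|\lesssim|\partial_pB_\pm|+d^{-1}|\partial_\tau B_\pm| .$$

The Jacobian there is comparable to $d$. Hence (17) gives

$$\|B_\pm\|_{L^2}^2+\|\partial_\pm B_\pm\|_{L^2}^2\lesssim\varepsilon,\qquad \|\nabla B_\pm\|_{L^2}^2\lesssim1/\varepsilon .$$

The pair $F=(G_+-B_+,\,G_-+B_-)$ is matched, with $N(F)^2\lesssim1/\varepsilon$ and $D(F)^2\lesssim\varepsilon$. By Lemma 2, $u_\varepsilon=F_+-F_-$ has the required properties. ∎

**Proposition 8.** The absolutely continuous part of $\Lambda$ on $E(\mathcal S)H$ is unitarily equivalent to multiplication by $\lambda$ on $L^2(\mathcal T;\ell^2)$.

*Proof.* By Theorem A(1), this part is multiplication by $\lambda$ on a direct integral $\int^\oplus_{\mathcal T}\mathfrak h_\lambda\,d\lambda$ of separable Hilbert spaces. We must show that $\dim\mathfrak h_\lambda=\infty$ almost everywhere.

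Let $\mathcal F\subset L^2(\Omega)$ be a countable dense $\mathbb Q(i)$-linear subspace. Let $g_f(\lambda)\in\mathfrak h_\lambda$ be the fibre component of $g_f$. For almost every $\lambda\in\mathcal T$, the following hold.

- The map $f\mapsto g_f(\lambda)$ is linear on $\mathcal F$.
- $\Pi_f(\lambda,\varepsilon)\to\pi\|g_f(\lambda)\|^2$ for all $f\in\mathcal F$, by Fatou's theorem.
- $\operatorname{Per}(\lambda)\ne\Gamma$, since by §2.3 this fails at most once in each tongue.

Fix such a $\lambda$. By (16) and the Riesz representation theorem, each $v\in\mathcal W_\lambda$ has an associated $z_v\in\mathfrak h_\lambda$ with $\int f\bar v=\langle g_f(\lambda),z_v\rangle$ for all $f\in\mathcal F$. Since $\mathcal F$ is dense, linearly independent functions $v$ give linearly independent vectors $z_v$. ∎

## 7. The singular part

### 7.1. Waves carried by closed rays

Let $J$ be a chart, with strips $\Sigma_0,\dots,\Sigma_{2q-1}$. For $\eta\in L^2(J)$, let $h$ be the primitive of $\eta$ that vanishes at the left end of $J$. Define $h_j[\eta]\in H^1(\Omega)$ to be $h(\xi)$ on $\Sigma_j$, extended continuously by a constant on each side of the strip. Put

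$$G_+[\eta]=\sum_{j\text{ even}}h_j[\eta],\qquad G_-[\eta]=\sum_{j\text{ odd}}h_j[\eta].$$

Exactly one even strip and one odd strip end on each arc $p_j(J)$. So the traces of $G_+$ and $G_-$ have the same derivative. We add a constant to $G_-$ to make the pair matched. Then $U_J\eta=G_+[\eta]-G_-[\eta]$ defines a bounded operator $U_J:L^2(J)\to H$.

The function $\xi$ is constant along the chords of $\Sigma_j$, so $\xi_x=(-1)^jc(\psi(\xi))\,\xi_y$ there. Hence

$$\partial_xG_\pm[\eta]=\pm\partial_yG_\pm[c(\psi)\eta]. \tag{18}$$

Applying (18) twice gives $(U_J\eta)_{xx}=(U_J(c(\psi)^2\eta))_{yy}$. Since $(1+c(\psi)^2)\psi^2=1$, it follows that $\Delta U_J(\psi^2\eta)=(U_J\eta)_{yy}$. That is, $AU_J\eta=U_J(\psi^2\eta)$. Therefore

$$\varphi(\Lambda)U_J\eta=U_J(\varphi(\psi)\eta)\quad\text{for every bounded Borel function }\varphi. \tag{19}$$

By (18) and (19), the function $G_++G_-$ has the gradient prescribed in (5), with $u=U_J\eta$. So

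$$\nabla F_\pm[U_J\eta]=\nabla G_\pm[\eta]. \tag{20}$$

Write $\mathcal O$ as a countable union of charts with disjoint interiors. By Lemma 1(a), strips of the same parity from the same tongue have disjoint interiors. On each chart,

$$N(G[\eta])^2=\sum_j\int_{\Sigma_j}|\eta(\xi)|^2|\nabla\xi|^2$$

is the squared $L^2$ norm of $\eta$ for a positive continuous density. We use these densities to define $L^2(\mathcal O)$.

### 7.2. Completeness

**Proposition 9.** Let $K$ be a compact subset of a tongue, of Lebesgue measure zero. Then $\Lambda$ on $E(K)H$ is unitarily equivalent to multiplication by $\psi$ on $L^2(\psi^{-1}(K))$.

*Proof.* Let $u\in E(K)H$. By Proposition 6(b), $\nabla F_\pm[u]$ vanishes a.e. off $Z_\pm(K)$. If $\Phi\ne\emptyset$, then $Z_\pm(K)=\Phi$, and both Hilbert spaces are zero. So assume $\Phi=\emptyset$.

By Lemma 1(a), each point of $Z_\pm(K)$ lies on exactly one of its chords. Let $\psi_\pm$ denote the frequency of that chord.

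Since $K$ is null, it can be partitioned into finitely many compact sets $K_i$ of arbitrarily small diameter. By Proposition 6(b), the gradients $\nabla F_\pm[E(K_i)u]$ are supported in the disjoint sets $Z_\pm(K_i)$. Refining the partition, we get

$$\nabla F_\pm[\varphi(\Lambda)u]=\varphi(\psi_\pm)\,\nabla F_\pm[u]\qquad\text{for continuous }\varphi. \tag{21}$$

Take $\varphi=c$ and use (3). This gives $\partial_xF_\pm[u]=\pm c(\psi_\pm)\,\partial_yF_\pm[u]$ a.e. on $Z_\pm(K)$.

Now let $J$ be one of our charts in this tongue. Consider $F_+[u]$ on the even strips and $F_-[u]$ on the odd strips. The derivative of this function along the chords of $\Sigma_j$ vanishes almost everywhere. On the chords with frequency in $K$ we have just shown this. The other chords miss $Z_\pm(K)$, so the whole gradient vanishes there.

Thus on each strip the function is an $H^1$ function of $\xi$ alone. The traces of $F_+[u]$ and $F_-[u]$ agree, so it is the same function $h(\xi)$ on all $2q$ strips. Put $\eta_J=h'$. This function vanishes a.e. outside $\psi^{-1}(K)$.

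Define $Wu=(\eta_J)_J$. By Lemma 1(b), the strips cover $Z_\pm(K)$ up to countably many segments. Hence

$$\|Wu\|^2_{L^2(\mathcal O)}=N(F[u])^2\asymp\|u\|^2 .$$

So $W$ is bounded and injective, with closed range. If $\eta$ is supported in $J\cap\psi^{-1}(K)$, then $U_J\eta\in E(K)H$ by (19), and $WU_J\eta=\eta$ by (20). Therefore $W$ maps $E(K)H$ onto $L^2(\psi^{-1}(K))$.

Finally, (21) gives $W\Lambda=\psi W$. Both operators are self-adjoint, so the unitary factor in the polar decomposition of $W$ also intertwines them. ∎

**Proof of Theorem A(2).** Consider $\Lambda$ on $E(\mathcal S)H$, and multiplication by $\psi$ on $L^2(\mathcal O)$. By part (1), the singular parts of both operators are carried by one Lebesgue-null Borel subset of $\mathcal T$.

By inner regularity, this subset is a countable disjoint union of compact sets, each contained in a tongue, together with a set that is null for both spectral measures. Proposition 9 then shows that the two singular parts are unitarily equivalent.

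The absolutely continuous part of multiplication by $\psi$ is carried by $\mathcal T$ and has at most countable multiplicity. So it is absorbed by the summand $L^2(\mathcal T;\ell^2)$. Proposition 8 completes the proof. ∎

## 8. Proofs of the consequences

**Proof of Corollary B.** In a convex domain, $\lambda$ can fail to be simple only if $\pm c(\lambda)$ is the slope of a one-sided tangent at a corner, or of the tangent at a point of zero curvature. There are finitely many such slopes, and they can contribute only eigenvalues.

(1) If no tongue has positive length, then $E$ is carried by a countable set. Otherwise Theorem A gives absolutely continuous spectrum.

(2) On each component of $\mathcal O$, the analytic function $\psi$ is constant or has isolated critical points. So multiplication by $\psi$ has no singular continuous part. The pure point component of a free wave is almost periodic. The absolutely continuous component tends to $0$ weakly in $H$, by the Riemann–Lebesgue lemma, and hence strongly in $L^2(\Omega)$.

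(3) Describe ovals by their support functions, which form an open subset of $C^\infty(\mathbb S^1)$. Parametrize $\Gamma$ by the normal angle. All frequencies are simple, and $b_\lambda$ depends continuously in $C^1$ on $(\Omega,\lambda)$. Since $b_\lambda$ has no fixed points, each rational rotation number corresponds to at most one tongue.

For a compact interval $I\subset(0,1)$ and $q\ge2$, put

$$Y_{I,q}(\Omega)=\{p:\ b_\lambda^qp=p\text{ and }(b_\lambda^q)'(p)=1\text{ for some }\lambda\in I\}.$$

This compact set is upper semicontinuous in $\Omega$. So each condition $|Y_{I,q}|<1/n$ is open. By Baire's theorem and Theorem A, it suffices to show that $|Y_{I,q}|=0$ for a dense set of ovals.

For $0<k<q$, consider the condition that no $\lambda\in I$ has both $\rho(\lambda)=k/q$ and $b_\lambda^q=\mathrm{id}$. It is open. To see that it is dense, suppose that it fails at $\lambda$, and choose two distinct regular closed rays of frequency $\lambda$. Move $\Gamma$ slightly off one vertex of the first ray, leaving it unchanged near all other vertices of both rays.

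The second ray survives, so $\rho(\lambda)$ is unchanged. The first ray no longer closes after the same number of steps, because two of its consecutive lines now meet off the boundary. So $b_\lambda^q\ne\mathrm{id}$. By Lemma 1(a), the second ray also prevents $b_{\lambda'}^q=\mathrm{id}$ at any other frequency $\lambda'$ of this tongue. This proves density.

Analytic ovals satisfying these finitely many open dense conditions are therefore dense. For such an oval, $Y_{I,q}$ is countable. Otherwise, by Lemma 1 and analyticity, some $b_\lambda^q$ with $\lambda\in I$ would be the identity on an arc, and hence everywhere. ∎

**Proof of Theorem D.** Equation (1) reads $\partial_t^2u+\Lambda^2u=-g_f\cos\lambda t$. Since $u$ is real, its energy is $\|\partial_tu+i\Lambda u\|^2$. By Duhamel's formula, the square root of the energy at time $s$ is

$$\Big(\int\frac{\sin^2((\omega-\lambda)s/2)}{(\omega-\lambda)^2}\,d\mu_f(\omega)\Big)^{1/2}+O(1).$$

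For $s\le t$, the integrand is at most $\min(t^2,(\omega-\lambda)^{-2})$. Its average over $s\in[0,t]$ is comparable to this minimum. Hence

$$1+\mathcal E^*(t)\asymp1+t\,\Pi_f(\lambda,1/t). \tag{22}$$

Part (1) now follows from Proposition 5.

For part (3), take a chart $J$ about the neutral ray. Let $\eta_\varepsilon$ equal $\varepsilon^{-1/2}$ on an arc of length $\varepsilon^{1/2}$ about that ray, and $0$ elsewhere. On this arc $|\psi-\lambda|\lesssim\varepsilon$. So (19) gives $Q_\varepsilon(U_J\eta_\varepsilon)\lesssim\varepsilon^{1/2}$.

As $\varepsilon\to0$, the functions $U_J\eta_\varepsilon$ converge in $L^2$ to a real step function $u_0$. This function jumps across each chord of the ray, so it is nonzero. If $\int u_0f\ne0$, then (11) gives $\Pi_f(\lambda,\varepsilon)\gtrsim\varepsilon^{-1/2}$ for small $\varepsilon$. With (22), this proves (3).

Part (2) follows from (22) and Proposition 7 when $\operatorname{Per}(\lambda)\ne\Gamma$. When $\operatorname{Per}(\lambda)=\Gamma$, it follows from part (3). ∎
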